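# The adelic Mordell–Lang conjecture and the Brauer–Manin obstruction over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Poonen and Voloch that $\overline{X(K)}=X(\mathbb A)\cap\overline{A(K)}$ for every closed subscheme $X$ of every abelian variety $A$ over a function field $K$ in one variable. We deduce, unconditionally, that the Brauer–Manin obstruction is the only obstruction to the Hasse principle and weak approximation for every curve of genus at least 2 over a global function field. The method extends to semiabelian varieties and proves Skolem's exponential local-global conjecture over global function fields. The new ingredient is a recurrence argument for Frobenius acting on the Mordell–Weil group modulo $F^n-1$.

## 1. Introduction

Scharaschkin and Skorobogatov asked whether the Brauer–Manin obstruction determines the rational points of a curve over a global field. For function fields, Poonen and Voloch made a general conjecture [PV, Conjecture C]: every closed subscheme $X$ of an abelian variety $A$ satisfies
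$$\overline{X(K)}=X(\mathbb A)\cap\overline{A(K)}.\tag{1}$$
Call $X$ *coset-free* if $X_{\overline K}$ contains no translate of a nonzero abelian subvariety.

### Previous results

- Poonen and Voloch [PV] proved (1) in characteristic 0. In characteristic $p$ they proved it when $X$ is coset-free, $A_{\overline K}$ has no nonzero isotrivial quotient, and $A(K^s)[p^\infty]$ is finite. Over global function fields they obtained $X(K)=X(\mathbb A_K)^{\rm Br}$ under the same hypotheses.
- Creutz and Voloch, with an appendix by Rössler [CV3], proved $C(K)=C(\mathbb A_K)^{\rm Br}$ for nonisotrivial curves of genus at least 2.
- Creutz [Cr] proved (1) over global function fields for all $X$, provided $A_{\overline K}$ has no nonzero isotrivial quotient.
- For a constant curve $C$ over $\mathbb F(D)$, Creutz and Voloch [CV1] settled the case $g(D)<g(C)$ and reduced the general case to a question about maps $D(\overline{\mathbb F})\to C(\overline{\mathbb F})$. In [CV2] they proved a version for étale descent when $J_C$ is not an isogeny factor of $J_D$. The isotrivial case is recorded as open in [CV3].
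- Sun [Su1, Su2] obtained partial results for isotrivial semiabelian varieties and tori, including rank-one groups of units.

### New results

We remove all these restrictions.

**Theorem A.** Let $K$ be a function field in one variable over an arbitrary field $k$. Let $\Omega$ be a cofinite set of places of $K/k$ or, if $k$ is finite, any set of Dirichlet density 1. Form the adèle ring $\mathbb A$ using $\Omega$. Then (1) holds for every closed subscheme $X$ of every abelian variety $A/K$.

**Theorem B.** Let $K$ be a global function field and $X$ a closed subscheme of an abelian variety $A/K$. Suppose that $X$ is coset-free, or that the Tate–Shafarevich group of $A$ is finite. Then
$$\overline{X(K)}=X(\mathbb A_K)^{\rm Br}.$$
In particular, this holds for every smooth projective geometrically connected curve of genus at least 2 over $K$.

Both theorems rest on a result for semiabelian varieties $G$. A point is *bounded at $v$* if it lies in a compact subgroup of $G(K_v)$. Write $G_S(K)$ for the group of $K$-points bounded at all places outside $S$. This is $G(K)$ if $G$ is an abelian variety, and the group of $S$-units if $G=\mathbb G_m$.

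**Theorem C.** Let $G$ be a semiabelian variety over a global function field $K$, and $S$ a nonempty finite set of places. Let $\Gamma$ be $G_S(K)$ or, if $G$ is a torus, any subgroup of $G_S(K)$. Let $\Omega$ be a set of places of Dirichlet density 1 at each of which $\Gamma$ is bounded. Then for every closed subscheme $X\subset G$,
$$\overline{X(K)\cap\Gamma}=\overline\Gamma\cap\prod_{v\in\Omega}X(K_v)\qquad\text{in }\prod_{v\in\Omega}G(K_v).$$

**Corollary D** (Skolem's conjecture over global function fields). Let $\mathcal O_S$ be a ring of $S$-integers of a global function field, and $\Gamma$ a subgroup of $(\mathcal O_S^\times)^n$. A system of Laurent polynomial equations over $\mathcal O_S$ that has a solution in $\Gamma$ modulo every nonzero ideal has a solution in $\Gamma$.

**Corollary E.** Let $C,D$ be smooth projective geometrically connected curves over a finite field $\mathbb F$, with $g(C)\ge2$. Let $F$ be the Frobenius of $C$.

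1. Let $\psi:D(\overline{\mathbb F})\to C(\overline{\mathbb F})$ be a Galois-equivariant map whose linear extension sends principal divisors to principal divisors. Then $\psi=F^\nu\circ\phi$ for a morphism $\phi:D\to C$ and some $\nu\in\widehat{\mathbb Z}$.
2. Let $\pi_1(D)\to\pi_1(C)$ be a continuous homomorphism over $\operatorname{Gal}(\overline{\mathbb F}/\mathbb F)$ that maps each decomposition group onto an open subgroup of a decomposition group. Then it is conjugate to the homomorphism induced by a morphism $D\to C$.

Part 1 answers Question 1.4 of [CV1]. Zilber [Zi] had treated bijections that induce isomorphisms of Jacobians. Our proof also gives Conjecture 1.1 of [CV2].

### Method

Suppose $X\subset A$ are defined over $\mathbb F_q$, and let $Q\in\overline{A(K)}$ reduce into $X$ at every place. Modulo $F^n-1$, the point $Q$ is represented by a rational point of height $O(q^n)$ that meets $X$ at about $q^n$ points of the base curve. This falls short, by a constant factor, of forcing the rational point into $X$.

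However, all the points $F^jQ$ also reduce into $X$. By the pigeonhole principle, some of their differences have representatives of height at most $\varepsilon q^n$. These must lie on a difference variety of $X$, and from them we recover a rational point of $X$ that approximates $Q$.

Section 3 carries this out. Sections 4–6 reduce the general case to it, using the Manin–Mumford theorem in characteristic $p$. The argument depends on Frobenius and says nothing about number fields.

## 2. Preliminaries

Until Section 7, $K$ is a global function field of characteristic $p$, and $\overline{\mathbb F}\subset\overline K$ is the algebraic closure of $\mathbb F_p$. The letter $L$ denotes a finite extension of $K$ in $\overline K$. A superscript $s$ denotes separable closure. For a place $w$ of $\overline K$, the completions $L_w$ lie in the completion $\mathbf C_w$ of $\overline K$, which is algebraically closed. Recall that $L_w/L$ is separable.

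A semiabelian variety over $\overline K$ is *constant* if it is defined over $\overline{\mathbb F}$. Its torsion points are then its $\overline{\mathbb F}$-points. A model over a finite field gives a Frobenius endomorphism, and any two of these have a common power.

Stabilizers of subvarieties are always taken with their reduced structure. If $X$ is irreducible with finite stabilizer and $g$ is an isogeny, then $g(X)$ has finite stabilizer. Indeed, $g^{-1}(\operatorname{Stab}g(X))$ permutes the finitely many components of $g^{-1}g(X)$.

**Bounded points.** Let $G/L$ be semiabelian with split maximal torus $T$. If $U\subset G(L_w)$ is a compact open subgroup, then $T(L_w)+U$ has finite index, because $G/T$ is proper. Hence the valuation map on $T(L_w)$ extends uniquely to a locally constant homomorphism
$$\lambda_w:G(L_w)\to X_*(T)\otimes\mathbb Q.$$
It is functorial in $G$, and its kernel is the compact group of bounded points.

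We say that $G$ has *good reduction* at a place if it extends there to an extension of an abelian scheme by a torus. At such a place, bounded means integral. The groups $G_S(K)$ are finitely generated, by the Mordell–Weil and unit theorems.

**Completions.** For a finitely generated group $\Gamma\subset G(\overline K)$, put $\widehat\Gamma=\Gamma\otimes\widehat{\mathbb Z}$. This functor is exact. If $\Gamma$ is bounded at $w$, its inclusion in $G(\mathbf C_w)$ extends to a continuous homomorphism $P\mapsto P_w$ on $\widehat\Gamma$.

For $P\in\widehat\Gamma$, let $d_\Gamma(P)$ be the least dimension of a closed subset $Y\subset G_{\overline K}$ such that $P$ lies in the closure of $Y\cap\Gamma$ in $\widehat\Gamma$. Such a $Y$ may be taken irreducible. By continuity it contains every $P_w$.

**Lemma 2.1.** Let $f:G\to G'$ be a homomorphism, and let $\Gamma'\subset G'(\overline K)$ contain $f(\Gamma)$ with finite index. Then
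$$d_\Gamma(P)\le d_{\Gamma'}(fP)+\dim\ker f.$$

*Proof.* Suppose $fP$ lies in the closure of $Y'\cap\Gamma'$. Given $N\ge1$, choose $\gamma\in\Gamma$ with $P\in\gamma+N\widehat\Gamma$. Since $f(N\Gamma)$ has finite index in $\Gamma'$, the coset $f(\gamma)+f(N\Gamma)$ meets $Y'$. So $\gamma+N\Gamma$ meets $f^{-1}(Y')$. ∎

**Thick sets.** For a place $v$ of $L$, put $\deg v=[\mathbb F_v:\mathbb F_p]$. The degree of a finite set of places is the sum of their degrees. A set $\Pi$ of places of $L$ is *thick* if there is $\delta>0$ such that every positive integer has a multiple $n$ with
$$\deg\{v\in\Pi:\deg v\mid n\}\ge\delta p^n.$$
Otherwise $\Pi$ is *thin*. Finite sets are thin, and so are finite unions of thin sets. The places of a finite extension that lie above a thin set form a thin set.

## 3. Frobenius recurrence

**Theorem 3.1.** Let $G$ be a semiabelian variety over a finite subfield $\mathbb F\subset L$, with Frobenius $F$. Let $X\subset G$ be a geometrically integral closed subvariety over $\mathbb F$ with trivial stabilizer. Let $\Gamma\subset G(L)$ be finitely generated with $F\Gamma\subset\Gamma$, and let $Q\in\bigcap_nF^n\widehat\Gamma$.

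Let $\Pi$ be a thick set of places at which $\Gamma$ is integral. Suppose that the reductions $Q(v)\in G(\mathbb F_v)$, for $v\in\Pi$, lie in $X$ and are Zariski dense in $X$. Then $d_\Gamma(Q)\le\dim X$.

We first record what we need about heights. Embed $G$ in a projective space over $\mathbb F$, and use Segre embeddings for products. For $x\in\mathbb P^r(L)$, put
$$h(x)=-\sum_v\deg v\cdot\min_i v(x_i),$$
and let $x(v)$ be the reduction of $x$ at $v$. Then $h(x,y)=h(x)+h(y)$. If $F$ raises coordinates to the $q$-th power, then $h(Fx)=q\,h(x)$. For quasi-projective varieties over $\mathbb F$ we have the following.

**(H1)** For a morphism $\phi:V\to V'$ there is $c$ such that $h(\phi x)\le c\,h(x)$ for all $x\in V(L)$.

**(H2)** For a closed subset $Y\subset V$ there is $c$ such that $\deg\{v:x(v)\in Y\}\le c\,h(x)$ for all $x\in V(L)\setminus Y(L)$.

**(H3)** If $x\ne y$, then $\deg\{v:x(v)=y(v)\}\le h(x)+h(y)$.

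For (H1), cover $V$ by finitely many open sets on which $\phi$ is given by forms over $\mathbb F$. For (H2), one of the finitely many forms defining the closure of $Y$ is nonzero at $x$, and we count its zeros. For (H3), do the same with a nonzero $x_iy_j-x_jy_i$.

*Proof of Theorem 3.1.*

**Step 1: the difference map.** We use the Faltings–Zhang map (cf. [Zh])
$$\Delta:X^{m+1}\to G^m,\qquad(x_0,\dots,x_m)\mapsto(x_1-x_0,\dots,x_m-x_0).$$
Its fibre through $(x_i)$ is identified with $I_m=\bigcap_{i\le m}(X-x_i)$.

Take independent generic points $x_0,x_1,\dots$ of $X$. The sets $I_m$ decrease, so $I_m=I_{m+1}$ for some $m\ge1$. Then $I_m+x_{m+1}\subset X$. As $x_{m+1}$ is generic over $x_0,\dots,x_m$, this gives $I_m+X\subset X$, so $I_m=\{0\}$. Fix this $m$.

Let $W$ be the closure of the image of $\Delta$. We have shown that $\mathbb F(X^{m+1})/\mathbb F(W)$ is purely inseparable. So there are a dense open $W^\circ\subset W$ and a morphism $\rho:W^\circ\to X$ over $\mathbb F$ such that $\rho\Delta=F^e\circ\mathrm{pr}_0$ on $\Delta^{-1}(W^\circ)$, for some $e$.

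We may replace $F$ by any power, since this preserves the hypotheses. Write $q$ for the power to which $F$ raises coordinates. For $q$ large, and after composing $\rho$ with a Frobenius map, the following hold.

(a) $\rho\Delta(x_0,\dots,x_m)=Fx_0$ on $\Delta^{-1}(W^\circ)$.

(b) $h(x\pm y)\le\frac q2\,(h(x)+h(y))$ for all $x,y\in G(L)$.

(c) For all $0\le j_0<\dots<j_m$, there is $v\in\Pi$ with $\Delta(F^{j_0}Q(v),\dots,F^{j_m}Q(v))\in W^\circ$.

Assertion (b) follows from (H1). To prove (c), choose a dense affine open $U\subset X$ and a finite surjection $U\to\mathbb A^d$ over $\mathbb F$. The image of $U^{m+1}\setminus\Delta^{-1}(W^\circ)$ in $(\mathbb A^d)^{m+1}$ lies in the zero set of a nonzero polynomial $\Phi(T_{i,l})$. If $q>\deg\Phi$, the substitution $T_{i,l}\mapsto T_l^{q^{j_i}}$ sends distinct monomials of $\Phi$ to distinct monomials. Thus
$$\{x\in X:\Delta(F^{j_0}x,\dots,F^{j_m}x)\in W^\circ\}$$
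is a nonempty open set, and so contains some $Q(v)$.

**Step 2: a colouring.** Since $F^n-1$ is an isogeny, it is invertible on $\Gamma\otimes\mathbb Q$. Hence
$$\Gamma_n:=\Gamma/(F^n-1)\Gamma=\widehat\Gamma/(F^n-1)\widehat\Gamma$$
is finite.

*Claim. For each $\varepsilon>0$ there is an integer $r(\varepsilon)$ with the following property. For every $n$, the set $\Gamma_n$ can be coloured with $r(\varepsilon)$ colours so that the difference of any two classes of the same colour has a representative in $\Gamma$ of height at most $\varepsilon q^n$.*

We use expansions in base $F$ (cf. [BM]). Write $\Gamma=\Gamma_{\rm tors}\oplus\mathbb Z^s$. Given $\gamma\in\Gamma$, let $\theta_i\in[0,1)^s$ be the fractional part of $F^i(F^n-1)^{-1}\gamma\in\mathbb Q^s$. Then $\theta_n=\theta_0$. The vectors $e_i=F\theta_i-\theta_{i+1}$ are integral, and are bounded independently of $n$ and $\gamma$. Modulo torsion,
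$$\sum_{i=0}^{n-1}F^{n-1-i}e_i=(F^n-1)\theta_0\equiv\gamma\pmod{(F^n-1)\Gamma}.$$
Absorb the torsion into the last digit. We obtain a finite set $\Sigma\subset\Gamma$, independent of $n$, such that every class in $\Gamma_n$ has a representative $\sum_{i<n}F^id_i$ with all $d_i\in\Sigma$. Choose one for each class.

Let $M$ bound the heights of the elements of $\Sigma-\Sigma$. By (b) and induction on $t$,
$$h\Big(\sum_{i<t}F^i(d_i-d_i')\Big)\le Mq^t\qquad(d_i,d_i'\in\Sigma).$$
Choose $k$ with $Mq^{-k}\le\varepsilon$, and colour each class by its $\min(k,n)$ leading digits. This proves the claim, with $r(\varepsilon)=|\Sigma|^k$.

**Step 3: a point of $X$ of small height.** Put $\Pi_n=\{v\in\Pi:\mathbb F_v\subset\mathbb F_{q^n}\}$. Reduction at any $v\in\Pi_n$ factors through $\Gamma_n$. Fix $\delta>0$ such that every positive integer has a multiple $n$ with
$$\deg\Pi_n\ge\delta q^n.\tag{2}$$

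Let $c\ge1$ be valid in (H1) for $\rho$, and in (H2) for the closed subsets $W$ and $W\setminus W^\circ$ of $G^m$. Put $r=r(\delta/4)$. Choose $\varepsilon>0$ with
$$c\,m\,\varepsilon\,q^{r+1}<\delta/4,\tag{3}$$
and put $J=m\,r(\varepsilon)$. For each tuple $0\le j_0<\dots<j_m\le J$, fix a place as in (c). None of these choices depends on $n$.

Now let $n>J$ satisfy (2) and be divisible enough that $\Pi_n$ contains these finitely many places. Among the classes of $Q,FQ,\dots,F^JQ$, some $m+1$ have the same $\varepsilon$-colour. Let their exponents be $j_0<\dots<j_m$. We obtain $\gamma=(\gamma_1,\dots,\gamma_m)\in\Gamma^m$ with
$$\gamma_i\equiv F^{j_i}Q-F^{j_0}Q\ \text{ in }\Gamma_n,\qquad h(\gamma)\le m\varepsilon q^n.$$
For every $v\in\Pi_n$,
$$\gamma(v)=\Delta(F^{j_0}Q(v),\dots,F^{j_m}Q(v))\in W.$$
By (H2), (2) and (3), it follows that $\gamma\in W(L)$. Its reduction at the place fixed for $(j_0,\dots,j_m)$ lies in $W^\circ$, so $\gamma\in W^\circ(L)$.

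By (H2) again, the set $\Pi_n'=\{v\in\Pi_n:\gamma(v)\in W^\circ\}$ has degree at least $\frac34\delta q^n$. Put $y=\rho(\gamma)\in X(L)$ and $j=j_0+1$. By (H1) and (a),
$$h(y)\le cm\varepsilon q^n,\qquad y(v)=F^jQ(v)\quad\text{for }v\in\Pi_n'.$$

**Step 4: returning to $\Gamma$.** We do not know that $y\in\Gamma$, so we apply the pigeonhole principle again, with the coarser colouring. Two of $F^jQ,\dots,F^{j+r}Q$ have the same $(\delta/4)$-colour. Hence there are $0\le a<b\le r$ and $\beta\in\Gamma$ such that, with $\alpha=F^b-F^a$,
$$\beta\equiv\alpha F^jQ\ \text{ in }\Gamma_n,\qquad h(\beta)\le\tfrac14\delta q^n.$$
By (b) and (3), $h(\alpha y)\le q^{r+1}h(y)<\frac14\delta q^n$. The points $\beta$ and $\alpha y$ have the same reduction at every place of $\Pi_n'$. So (H3) gives $\beta=\alpha y$, and therefore $\beta\in\Gamma\cap\alpha(X)$.

**Step 5: passing to the limit.** Put $\beta_n=F^{2n-j}\beta$, which also lies in $\Gamma\cap\alpha(X)$. Since $n\ge j$ and $Q\in F^n\widehat\Gamma$,
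$$\beta_n-\alpha Q\in(F^n-1)\widehat\Gamma\cap F^n\widehat\Gamma.$$
Fix $N\ge1$. If $n$ is sufficiently divisible, then $F^n$ is idempotent on the finite group $\Gamma/N\Gamma$. The images of $F^n$ and $F^n-1$ in that group then meet trivially, so $\beta_n\equiv\alpha Q\pmod{N\widehat\Gamma}$.

There are only finitely many possible $\alpha$, so one of them occurs for $N=i!$ for infinitely many $i$. For this $\alpha$, the point $\alpha Q$ lies in the closure of $\Gamma\cap\alpha(X)$. Since $\alpha$ is an isogeny, Lemma 2.1 gives $d_\Gamma(Q)\le\dim X$. ∎

## 4. A generic place

The components of an adelic point may lie on different irreducible components of $X$. We select one by means of an ultrafilter on the set of places.

In this section cohomology is flat cohomology. If $G/L$ is an abelian variety or $\mathbb G_m$, and $\ell$ is any prime, put
$$\mathcal H_\ell(L,G)=\varprojlim_mH^1(L,G[\ell^m]).$$
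A non-torsion class stays non-torsion over any finite extension. For separable extensions this follows from corestriction. For $L^{1/p}/L$ it holds because $[p]$ factors through the relative Frobenius.

The next lemma is a variant of [Cr, Proposition 3.1]. The use of weights goes back to Serre [Se].

**Lemma 4.1.** Let $c_i\in\mathcal H_{\ell_i}(L,G_i)$ be finitely many non-torsion classes, and let $\Omega$ be a set of places of $L$ of Dirichlet density 1. Then the set of $v\in\Omega$ at which every restriction $c_i|_{L_v}$ is nonzero is thick.

*Proof.* Discard any class that is nonzero at every place. Each remaining $c_i$ is represented by a tower of finite torsors that have points over some $L_v$. Since $L_v/L$ is separable, they have points over $L^s$. The inverse limit $E_i$ of their sets of $L^s$-points is a torsor under
$$T_i=\varprojlim_mG_i(L^s)[\ell_i^m],$$
a free $\mathbb Z_{\ell_i}$-module of finite rank. Let $V_i=T_i\otimes\mathbb Q$, and extend $E_i$ to an affine space $E_{i,\mathbb Q}$ under $V_i$.

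The group $\mathrm{Gal}_L$ acts affinely on $E_{i,\mathbb Q}$. No open subgroup has a fixed point. Otherwise averaging would give a fixed point of $\mathrm{Gal}_L$, the class of $E_i$ in $H^1(\mathrm{Gal}_L,T_i)$ would be torsion, and so would its image $c_i$.

Choose a place at which each $G_i$ has good reduction and its $p$-rank does not drop. Reduction there is injective on geometric torsion points. Let $\phi\in\mathrm{Gal}_L$ be a Frobenius element at that place. By Weil's theorem, the eigenvalues of $\phi$ on a given $V_i$ are algebraic numbers, all of whose complex absolute values equal one and the same number greater than 1. In particular $\phi$ has a unique fixed point in $E_{i,\mathbb Q}$. Take it as origin.

Fix $\ell$, and consider the image of $\mathrm{Gal}_L$ acting on $\prod_{\ell_i=\ell}E_{i,\mathbb Q}$. It is a compact $\ell$-adic Lie group, with Lie algebra
$$\mathfrak g\subset\Big(\bigoplus V_i\Big)\oplus\Big(\bigoplus\mathfrak{gl}(V_i)\Big).$$
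The eigenvalues of $\operatorname{Ad}\phi$ have absolute value greater than 1 on the first summand and equal to 1 on the second. So $\mathfrak g$ is the sum of its intersections with the two summands. Its intersection with $\bigoplus V_i$ projects nontrivially to each $V_i$, since otherwise an open subgroup would fix the origin of $E_{i,\mathbb Q}$. Hence every open subgroup of the image contains an element that acts on each of these $E_i$ as a nonzero translation.

Some open subgroup of $\mathrm{Gal}_L$ has pro-$\ell$ image for each of the finitely many primes $\ell$ involved. Its joint image is the product of these images. Thus some $\tau\in\mathrm{Gal}_L$ acts on every $E_i$ as translation by a vector $t_i\ne0$.

The commutator $\sigma=\phi\tau\phi^{-1}\tau^{-1}$ acts on $E_i$ as translation by $(\phi-1)t_i\neq0$, and acts trivially on $\overline{\mathbb F}$. Choose $m$ so that $\sigma$ has no fixed point on any of the finite sets $E_i/\ell_i^mT_i$. Let $L'/L$ be a finite Galois extension through which the action on these sets factors. Let $\Pi$ be the set of unramified places whose Frobenius class in $\operatorname{Gal}(L'/L)$ contains $\sigma$. For $v\in\Pi$, a decomposition group has no fixed point on any $E_i$, so every $c_i|_{L_v}$ is nonzero.

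Since $\sigma$ is trivial on constants, Chebotarev's theorem [FJ, §6.4] gives $\delta>0$ such that $\Pi$ contains at least $\delta p^n/n$ places of degree $n$, for all sufficiently divisible $n$. If $\Pi\cap\Omega$ were thin, the same would hold for $\Pi\setminus\Omega$ with $\delta/2$ in place of $\delta$. Then $\Pi\setminus\Omega$ would have positive lower Dirichlet density, a contradiction. ∎

Fix a set $\Omega$ of places of $K$ of density 1. Consider the following sets of places $w$ of $\overline K$:

- the set of $w$ above $\Omega$;
- for each $L$ and each thin set $\Pi$ of places of $L$, the set of $w$ not above $\Pi$;
- for each non-torsion class $c$ in any $\mathcal H_\ell(L,G)$, the set of $w$ with $c|_{L_w}\ne0$.

Any finitely many of these sets have a common element: pass to a common $L$ and apply Lemma 4.1. Fix an ultrafilter $\mathcal U$ containing them all. "For most $w$" means for all $w$ in some member of $\mathcal U$. Then:

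**(U1)** Most $w$ lie above $\Omega$.

**(U2)** If most $w$ lie above a set $\Pi$ of places of $L$, then $\Pi$ is thick.

**(U3)** Let $c$ lie in $\widehat{\mathrm{Sel}}(A)=\varprojlim\mathrm{Sel}^N(A)$ for an abelian variety $A/L$, or in the completion of a group of $S$-units of $L$. If $c_w=0$ for most $w$, then $c$ is torsion.

To see (U3), note that these groups embed in $\prod_\ell\mathcal H_\ell$, so each $\ell$-component of $c$ is torsion. Their torsion subgroups are finite. For the Selmer group this follows from the exact sequence
$$0\to\widehat{A(L)}\to\widehat{\mathrm{Sel}}(A)\to T\text{Ш}(A),\tag{4}$$
in which the Tate module $T\text{Ш}(A)$ of the Tate–Shafarevich group is torsion-free.

**Loci.** Let $G/\overline K$ be semiabelian, and let $x=(x_w)$ be a family of points $x_w\in G(\mathbf C_w)$ defined for most $w$. Its *locus* $\operatorname{loc}(x)$ is the smallest closed subset of $G_{\overline K}$ that contains $x_w$ for most $w$. It exists because $G$ is noetherian, and it is irreducible because $\mathcal U$ is an ultrafilter. For a morphism $f$, the locus of $f(x)$ is the closure of $f(\operatorname{loc}x)$. In particular every $P\in\widehat\Gamma$ has a locus.

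**Lemma 4.2.** Let $\Gamma\subset G(\overline K)$ be finitely generated and $P\in\widehat\Gamma$. If $\operatorname{loc}(P)$ is a point, then $P\in\Gamma$.

*Proof.* Let the point be $z$, and put $\Gamma'=\Gamma+\mathbb Zz$. Then $(P-z)_w=0$ for most $w$. Let $T$ be the maximal torus of $G$. By (U3) for $G/T$, some positive multiple of $P-z$ lies in $\widehat{\Gamma'\cap T}$. By (U3) for the coordinates of $T$, that multiple is torsion. So $P-z$ is torsion and lies in $\Gamma'$. Thus $P\in\widehat\Gamma\cap\Gamma'=\Gamma$. ∎

## 5. The shape of a locus

We use the following theorem of Pink and Rössler [PR] and Scanlon [Sc]; see also [Rö, Theorem 1.2].

**Manin–Mumford in characteristic $p$.** Let $G/\overline K$ be semiabelian. Let $X\subset G$ be an irreducible closed subvariety with trivial stabilizer in which torsion points are Zariski dense. Then $X$ is a translate of $u(X')$, where $G'$ is a constant semiabelian variety, $X'\subset G'$ is defined over $\overline{\mathbb F}$, and $u:G'\to G$ is a homomorphism with finite kernel.

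In particular, if $X-X$ generates $G$, then $G$ is isogenous to a constant semiabelian variety.

The next proposition is a form of Hrushovski's Mordell–Lang theorem [Hr], with additional information at one place. Its proof combines the use of Frobenius and Verschiebung in [AV] with the reduction to Manin–Mumford due to Rössler [Rö] and Corpet [Co].

**Proposition 5.1.** Let $G/L$ be semiabelian, and let $x=(x_w)_{w\in\mathcal W}$ be a family with $\mathcal W\in\mathcal U$. Assume:

$(*)$ For each $m$ there is $a_m\in G(L^s)$ such that $x_w-a_m\in p^mG(L_w^s)$ for all $w\in\mathcal W$.

Let $Z=\operatorname{loc}(x)$, and suppose that $Z-Z$ generates $G$. Then there are a surjective homomorphism $f:G_{\overline K}\to G_0$ onto a constant semiabelian variety, an irreducible closed $X_0\subset G_0$ defined over $\overline{\mathbb F}$ with trivial stabilizer, a point $a\in G_0(\overline K)$, and a place $w\in\mathcal W$, such that
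$$f(Z)=a+X_0,\qquad f(x_w)=a,$$
$$\dim\ker f=\dim\operatorname{Stab}Z=\dim Z-\dim X_0.$$

We need a lemma first.

**Lemma 5.2.** Let $X$ be an irreducible closed subvariety of a semiabelian variety $G$ over an algebraically closed field $\kappa$. If $X-X$ generates $G$, then the number of irreducible components of $[N]^{-1}X$ is bounded independently of $N$.

*Proof.* Choose $r$ such that the sum map $X^r\to G$ is dominant. The components of $[N]^{-1}X$ are the translates of one of them, $Y$, by $G[N](\kappa)$. Let $B$ be the stabilizer of $Y$ in $G[N](\kappa)$. The number of components is then the separable degree of the isogeny $G/B\to G$ induced by $[N]$.

The map $Y/B\to X$ is generically injective, so $\kappa((Y/B)^r)$ is purely inseparable over $\kappa(X^r)$. The sum map embeds $\kappa(G/B)$ in $\kappa((Y/B)^r)$. Hence the separable closure of $\kappa(G)$ in $\kappa(G/B)$ lies in $\kappa(X^r)$. Its degree is at most that of the algebraic closure of $\kappa(G)$ in $\kappa(X^r)$, which is finite. ∎

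*Proof of Proposition 5.1.* We say that an irreducible subvariety is *defined over* a field if it comes from a geometrically integral variety over that field.

**Step 1: a tower of geometrically integral varieties.** Write $x_w=a_m+p^my_{m,w}$ with $y_{m,w}\in G(L_w^s)$, and put $Z_m=\operatorname{loc}((y_{m,w})_w)$. Then $Z=a_m+[p^m]Z_m$.

Each $Z_m$ is defined over $L^s$. Indeed, expand the coefficients of an equation of $Z_m$ in a basis of $\overline K$ over $L^s$. Since $L_w^s$ and $\overline K$ are linearly disjoint over $L^s$, each component of the equation vanishes at most $y_{m,w}$, and hence on $Z_m$.

Fix $w\in\mathcal W$ of good reduction with $x_w\in Z$. Let $M\subset\mathbf C_w$ be the completed maximal unramified extension of $L_w$. Put
$$X=Z-x_w,\qquad X_m=Z_m-y_{m,w}.$$
Then $0\in X$, and $X_m$ is a component of $[p^m]^{-1}X$ defined over $M^s$.

The number of components of $[p^m]^{-1}X$ is nondecreasing in $m$. By Lemma 5.2 it is constant for $m\ge m_0$, say. So each component of $[p^{m_0}]^{-1}X$ has irreducible preimage under every $[p^j]$. One such component $Y$ equals $[p^j]X_{m_0+j}$ for all $j$ in an infinite set $\mathcal J$.

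Replace $M$ by a finite separable extension over which $Y$ is defined. For $j\in\mathcal J$, the reduced preimage $Y_j=[p^j]^{-1}Y$ equals $X_{m_0+j}$. It is therefore defined over $M^s$, and it is Galois-stable. So it is defined over $M$.

**Step 2: lifting points.** Let $R\cong\overline{\mathbb F}[[t]]$ be the valuation ring of $M$, and let $\mathcal G/R$ be the good model of $G$. Let $\mathcal Y$ and $\mathcal Y_j$ be the scheme-theoretic closures of $Y$ and $Y_j$. Since $[p^j]$ is finite and flat on $\mathcal G$, we have $\mathcal Y_j=[p^j]^{-1}\mathcal Y$ as sets.

Factor $[p^j]$ into the relative Frobenius and the Verschiebung:
$$\mathcal G\xrightarrow{\ \mathrm{Fr}^j\ }\mathcal G^{(p^j)}\xrightarrow{\ \mathrm V^j\ }\mathcal G.$$
This shows that $p^jz$ modulo $t^{p^j}$ depends only on $z$ modulo $t$.

Put $\mathcal D=\bigcap_jp^j\mathcal G(R)$. Reduction $\mathcal D\to\mathcal G(\overline{\mathbb F})$ is surjective. To see this, take $\bar z_0\in\mathcal G(\overline{\mathbb F})$, choose $\bar z_i$ with $p\bar z_{i+1}=\bar z_i$, and lift them to $z_i\in\mathcal G(R)$. The limits $\zeta_i=\lim_jp^jz_{i+j}$ exist and satisfy $p\zeta_{i+1}=\zeta_i$. So $\zeta_0\in\mathcal D$ lifts $\bar z_0$.

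We claim that
$$\text{if }\zeta\in\mathcal D\text{ reduces into }\mathcal Y(\overline{\mathbb F}),\text{ then }\zeta\in\mathcal Y(R).\tag{5}$$
Let $j\in\mathcal J$. The scheme $\mathcal Y_j^{(p^j)}$ is flat over $R$. Its generic fibre is reduced, by Step 1, and is the image of $Y_j$ under $\mathrm{Fr}^j$. Hence $\mathrm V^j$ maps $\mathcal Y_j^{(p^j)}$ into $\mathcal Y$ as a scheme.

Write $\zeta=p^jz$ with $z\in\mathcal G(R)$. Then $z$ lies on $\mathcal Y_j$ modulo $t$. Raising local equations to the power $p^j$ shows that $\mathrm{Fr}^j(z)$ lies on $\mathcal Y_j^{(p^j)}$ modulo $t^{p^j}$. So $\zeta$ lies on $\mathcal Y$ modulo $t^{p^j}$. Since $\mathcal J$ is infinite, (5) follows.

**Step 3: torsion points.** As $0\in X$, the variety $Y$ contains a $p^{m_0}$-torsion point, which is integral. So the special fibre of $\mathcal Y$ is nonempty, of dimension $\dim Y$. By Step 2, the set $\mathcal D\cap\mathcal Y(R)$ surjects onto $\mathcal Y(\overline{\mathbb F})$. Comparing dimensions shows that it is Zariski dense in $Y$.

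By (5), this set is stable under the kernel $\mathcal D_0$ of reduction on $\mathcal D$. Thus $\mathcal D_0$ stabilizes $Y$, and $p^{m_0}\mathcal D_0$ stabilizes $X$.

Let $\pi:G\to G/\operatorname{Stab}Z$ be the quotient map over $\overline K$. Since $\mathcal D/\mathcal D_0=\mathcal G(\overline{\mathbb F})$ is a torsion group, so is $\pi(\mathcal D)$. Hence torsion points are dense in $\pi(X)$. In particular $\pi(X)$ is defined over $\overline K$. It has trivial stabilizer, so $\pi(x_w)$ is the unique point that translates $\pi(X)$ to $\pi(Z)$. Therefore $\pi(x_w)$ is $\overline K$-rational.

By Manin–Mumford there is an isogeny $g:G/\operatorname{Stab}Z\to G_0$ with $G_0$ constant. The variety $X_0=g\pi(X)$ has dense torsion points, so it is defined over $\overline{\mathbb F}$. Its stabilizer is finite, and after dividing $G_0$ by this stabilizer we may assume it is trivial. Take $f=g\pi$ and $a=f(x_w)$. ∎

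## 6. Proof of Theorem C

The special form of $\Gamma$ is used only in the following lemma.

**Lemma 6.1.** Let $G$ and $\Gamma$ be as in Theorem C. Let $H\subset G_{\overline K}$ be a semiabelian subvariety in which $\Gamma\cap H$ is Zariski dense. Let $f:H\to G_0$ be a surjective homomorphism with $G_0$ constant. Then $f(\Gamma\cap H)\otimes\mathbb Q$ is stable under some Frobenius endomorphism of $G_0$.

*Proof.* If $G$ is a torus, then so is $G_0$, and some Frobenius of $G_0$ is multiplication by a power of $p$. So assume $\Gamma=G_S(K)$.

The group $\operatorname{Aut}(\overline K/K)$ preserves $H$. Let $f^\sigma$ run over the finitely many conjugates of $f$, and put
$$g=(f^\sigma):H\to\prod G_0^\sigma.$$
The image $g(H)$ has dense torsion points, so it is defined over $\overline{\mathbb F}$. Choose $\mathbb F_q$ over which $g(H)$ and all $G_0^\sigma$ are defined, and let $F$ be the $q$-power Frobenius.

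Let $x\in\Gamma\cap H$, and choose $y\in H(\overline K)$ with $g(y)=Fg(x)$. We may assume that $y$ is bounded outside $S$, for the following reason. Let $T'$ be the maximal torus of $\ker g$. Choose $L$ over which $H$, $g$ and $y$ are defined and the tori split. For $w$ outside $S$, the vector $\lambda_w(y)$ lies in $X_*(T')\otimes\mathbb Q$. It depends only on $w|_L$, and vanishes at all but finitely many places of $L$. The ring of $S$-integers of $L$ has finite class group, so some $u\in T'(\overline K)$ has $\lambda_w(u)=\lambda_w(y)$ for all $w$ outside $S$. Replace $y$ by $y-u$.

Now $f^\sigma(y)=Ff^\sigma(x)$ for all $\sigma$. Applying $\sigma^{-1}$ gives $f(\sigma^{-1}y)=Ff(x)$. Let $y'$ be the sum of the $e$ distinct conjugates of $y$. It is defined over a purely inseparable extension of $K$, so $p^iy'\in G(K)$ for some $i$. Then $p^iy'\in\Gamma\cap H$, and $f(p^iy')=ep^iFf(x)$. ∎

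**Theorem 6.2.** Let $G$ and $\Gamma$ be as in Theorem C. Every $P\in\widehat\Gamma$ lies in the closure of $\operatorname{loc}(P)\cap\Gamma$.

*Proof.* Put $Z=\operatorname{loc}(P)$. It suffices to prove
$$d_\Gamma(P)\le\dim Z.\tag{6}$$
Indeed, $P$ then lies in the closure of $Y\cap\Gamma$ for an irreducible $Y$ with $\dim Y\le\dim Z$. This $Y$ contains every $P_w$, so it contains $Z$, and so $Y=Z$.

**Step 1: reduction to the generated subgroup.** Let $H$ be the semiabelian subvariety generated by $Z-Z$. The image of $P$ in $G/H$ has a point as its locus. By Lemma 4.2 there is $\gamma\in\Gamma$ with $P-\gamma\in\widehat{\Gamma\cap H}$. The Zariski closure of $\Gamma\cap H$ is a subgroup of $H$ containing $Z-\gamma$, so it equals $H$.

To prove (6), we may replace $(G,\Gamma,P)$ by $(H,\Gamma\cap H,P-\gamma)$. Now $Z-Z$ generates $G$, and the conclusion of Lemma 6.1 holds for every constant quotient of $G$.

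**Step 2: passage to a constant group.** Let $\mathcal W$ be the set of places at which $\Gamma$ is bounded. The family $(P_w)$ satisfies $(*)$, because $\widehat\Gamma=\Gamma+p^m\widehat\Gamma$. Take $f,G_0,X_0,a,w$ from Proposition 5.1.

Choose $\mathbb F_q$ over which $G_0$ and $X_0$ are defined, and whose Frobenius $F$ preserves $f(\Gamma)\otimes\mathbb Q$. Choose $L\supset\mathbb F_q$ over which $G$, $f$ and $a$ are defined. Let $S'$ be the finite set of places of $L$ at which $f(\Gamma)+\mathbb Za$ is not bounded. Since $a=f(P_w)$, the place $w$ does not lie above $S'$. Put
$$\Gamma'=(G_0)_{S'}(L),\qquad\Gamma_0=\{x\in\Gamma':Nx\in f(\Gamma)\text{ for some }N\ge1\}.$$
Both groups are finitely generated and $F$-stable, and $f(\Gamma)$ has finite index in $\Gamma_0$. The element
$$Q=f(P)-a\in\widehat{\Gamma'}$$
has locus $X_0$ and satisfies $Q_w=0$.

**Step 3: $Q$ is infinitely divisible by $F$.** Given $m$, write $Q=\beta+F^mQ'$ with $\beta\in\Gamma'$ and $Q'\in\widehat{\Gamma'}$. Since $Q_w=0$, we have $\beta\in F^mG_0(L_w)$. As $L\cap L_w^{q^m}=L^{q^m}$, it follows that $\beta=F^m\beta'$ with $\beta'\in G_0(L)$. The point $\beta'$ is integral wherever $\beta$ is, so $\beta'\in\Gamma'$. Thus $Q=F^mQ_m$ for some $Q_m\in\widehat{\Gamma'}$.

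Consider the lattice $\Lambda=\Gamma'/\Gamma_0$. The eigenvalues of $F$ on $\Lambda$ have absolute value $\sqrt q$ or $q$. So $F$ is injective on $\Lambda$ and on $\widehat\Lambda$. It is bijective on the sublattice $\bigcap_mF^m\Lambda$, and taking determinants shows that this sublattice is zero.

The image of $Q$ in $\widehat\Lambda$ is the class of $-a$. It lies in $\Lambda\cap F^m\widehat\Lambda=F^m\Lambda$ for every $m$, so it is zero. Hence $a\in\Gamma_0$, and by injectivity $Q_m\in\widehat{\Gamma_0}$. Thus $Q\in\bigcap_mF^m\widehat{\Gamma_0}$.

**Step 4: conclusion.** For $v\notin S'$ we now have
$$Q_v\in\bigcap_mF^mG_0(L_v)=G_0(\mathbb F_v),$$
so $Q_v$ equals its reduction $Q(v)$. Let $\Pi$ be the set of $v\notin S'$ with $Q_v\in X_0$. Since $\operatorname{loc}(Q)=X_0$, the set $\Pi$ is thick by (U2), and the points $Q(v)$ for $v\in\Pi$ are Zariski dense in $X_0$.

Theorem 3.1 gives $d_{\Gamma_0}(Q)\le\dim X_0$. Since $a\in\Gamma_0$, also $d_{\Gamma_0}(fP)\le\dim X_0$. By Lemma 2.1,
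$$d_\Gamma(P)\le\dim X_0+\dim\ker f=\dim Z.\qquad∎$$

*Proof of Theorem C.* The inclusion $\subset$ is clear. By compactness, $\overline\Gamma$ is the image of $\widehat\Gamma$. Suppose that $P\in\widehat\Gamma$ has $P_v\in X(K_v)$ for all $v\in\Omega$. By (U1), $\operatorname{loc}(P)\subset X_{\overline K}$. By Theorem 6.2, $P$ is a limit of points of $X(K)\cap\Gamma$. ∎

## 7. The remaining proofs

### Theorem A

Characteristic 0 is [PV, Theorem A], and finite $k$ is covered by Theorem C. So let $k$ be infinite of characteristic $p$.

Fix $v_0\in\Omega$ of good reduction, and let $\Gamma^1\subset A(K)$ be the kernel of reduction at $v_0$. This subgroup is open in the adelic topology. It has finite intersection with the group of constant points coming from the trace of $A$ over $K\overline k$. So it is finitely generated, by the Lang–Néron theorem.

*Suppose $k$ is algebraic over $\mathbb F_p$.* A point $P\in X(\mathbb A)\cap\overline{A(K)}$ lies in the closure of a single coset $a+\Gamma^1$. Choose a global field $K_0\subset K$ with $K=K_0k$, over which $A$, $X$, $a$ and $\Gamma^1$ are defined. Let $\Omega_0$ be the cofinite set of its places below $\Omega$. The compact group $\prod_{v\in\Omega_0}A(K_{0,v})$ embeds continuously in $A(\mathbb A)$. So $P$ comes from a point of $\overline{A(K_0)}$ whose components lie on $X$. Now apply Theorem C over $K_0$.

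*Suppose $k$ is not algebraic over $\mathbb F_p$.* We use Néron's specialization argument to show that $A(K)$ is discrete. It is then closed, and (1) follows.

Fix a prime $\ell\ne p$. After enlarging $K$, we may assume that $k$ is algebraically closed and that $A[\ell]\subset A(K)$. Choose an infinite finitely generated subfield $k_0\subset k$ and a smooth geometrically connected curve $D_0/k_0$ with $K=k(D_0)$, such that $A$ and the points of $\Gamma^1$ and $A[\ell]$ are defined over $K_0=k_0(D_0)$.

The group $A(K_0)$ is finitely generated, so $K_1=K_0(\ell^{-1}A(K_0))$ is a finite separable extension. Since $k_0$ is Hilbertian, infinitely many closed points of $D_0$ are inert in $K_1$. Choose such a point $v$, of good reduction and lying below $\Omega$. Let $N\subset A(K_0)$ be the kernel of reduction at $v$.

By Hensel's lemma, each $\gamma\in N$ equals $\ell\gamma'$ for some $\gamma'\in A(K_{0,v})$ that reduces to zero. The field $K_0(\gamma')\subset K_1$ embeds in $K_{0,v}$, and $v$ is inert, so $\gamma'\in A(K_0)$. Thus $N=\ell N$, and $N$ is finite. So $\Gamma^1\cap N$ is a finite open subgroup of $A(K)$. ∎

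### Theorem B

The set $X(\mathbb A_K)^{\rm Br}$ is closed and contains $X(K)$. Conversely, let $P\in X(\mathbb A_K)^{\rm Br}$. By [PV, Theorem E], $A(\mathbb A_K)^{\rm Br}$ is contained in the image of $\widehat{\mathrm{Sel}}(A)$. So $P$ comes from a class $c\in\widehat{\mathrm{Sel}}(A)$.

By (4) and Theorem A, it suffices to show that $c$ maps to zero in $T\text{Ш}(A)$. This is clear if $\text{Ш}(A)$ is finite. So let $X$ be coset-free.

Then $Z=\operatorname{loc}(P)\subset X_{\overline K}$ has finite stabilizer. Let $H$ be the abelian subvariety generated by $Z-Z$, and let $\pi':A\to A/H$ be the quotient map. Choose a homomorphism $\pi:A\to H$ that restricts to an isogeny on $H$. Work over a finite extension $L$ over which these maps and the point $z=\pi'(Z)$ are defined.

By (U3), $\pi'(c)-z$ is torsion. So $\pi'(c)$ maps to zero in $T\text{Ш}((A/H)_L)$.

The family $\pi(P)$ satisfies $(*)$. Indeed, $H^1(L^s,H)=0$, so over $L^s$ the component of $\pi(c)$ at level $p^m$ is the Kummer class of a point $a_m\in H(L^s)$. The locus $\pi(Z)$ has finite stabilizer, and its differences generate $H$. By Proposition 5.1, $H$ is isogenous to a constant abelian variety. Enlarge $L$ so that this holds over $L$. Constant abelian varieties have finite Tate–Shafarevich groups [Mi], so $T\text{Ш}(H_L)=0$.

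The map $(\pi,\pi')$ is an isogeny. Hence the kernel of
$$T\text{Ш}(A)\to T\text{Ш}(H_L)\times T\text{Ш}((A/H)_L)$$
is killed by a positive integer. As $T\text{Ш}(A)$ is torsion-free, this kernel is zero. So $c$ maps to zero in $T\text{Ш}(A)$.

Finally, let $C$ be a curve of genus at least 2, and choose a finite separable $L/K$ with $C(L)\neq\emptyset$. As noted in [CV3], $C$ embeds in the abelian variety $\operatorname{Res}_{L/K}\operatorname{Jac}(C_L)$. It is coset-free there. ∎

### Corollary D

Solvability modulo a nonzero ideal defines a nonempty closed subset of $\widehat\Gamma$. These subsets have the finite intersection property, so they have a common point $P$. Then $P_v$ solves the system for every $v\notin S$. By Theorem C, the set of solutions in $\Gamma$ has nonempty closure. ∎

### Corollary E

Put $K=\mathbb F(D)$. By [CV1, Corollary 5.3], the maps $\psi$ in part 1 correspond to the points of $C(\mathbb A_K)^{\rm Br}\cap\prod_vC(\mathbb F_v)$. By Theorem B, $\psi$ is a pointwise limit of morphisms $D\to C$.

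By the Riemann–Hurwitz formula and the finiteness of $\mathbb F$, these morphisms have the form $F^{n_i}\circ\phi_i$ with $\phi_i$ in a fixed finite set. Pass to a subsequence along which $\phi_i$ is constant and $n_i$ converges in $\widehat{\mathbb Z}$. This proves part 1.

By [CV1, Theorem 4.2], every point of $\prod_vC(\mathbb F_v)$ that survives étale descent lies in the Brauer set. So it has the form $F^\nu\circ\phi$, which proves Conjecture 1.1 of [CV2].

By [CV2, Theorem 3.8], a homomorphism as in part 2 gives such a point, and is determined up to conjugacy by the induced map on closed points. The maps $F^\nu\circ\phi$ and $\phi$ agree on closed points, and part 2 follows. ∎
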